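\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{notation}[subsubsection]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Bt}{\widetilde{\mathbf{B}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\dan}{\text{-}\mathrm{an}}
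\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Adj}{Adj}

\begin{document}

\title{Locally analytic vectors and smooth models of the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite extension of $\Qp$, and let $K_\infty/K$ be an infinitely ramified Galois extension whose Galois group $\Gamma$ is a $p$-adic Lie group of dimension $d$. We determine the sheaf of $\Gamma$-locally analytic vectors on the Fargues--Fontaine curve of $K_\infty$, with no further assumption on the tower. Each stalk is an ind-\'etale extension of a local ring of the $d$-dimensional affine space. If the inertia subgroup has dimension at least two, and only then, the curve embeds locally as a compact subset of a smooth $d$-dimensional analytic space, in such a way that the locally analytic vectors are exactly the germs of analytic functions. If moreover $K_\infty$ contains the cyclotomic extension, one embedding works for a whole closed annulus.
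\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview and main theorems}

Let $K$ be a finite extension of $\Qp$. Many constructions in $p$-adic Hodge theory begin with the choice of an infinitely ramified tower $K_\infty/K$. To such a tower one attaches the period rings $\Bt^I_{K_\infty}$, which are the rings of functions on the annuli of a Fargues--Fontaine curve. These rings have no continuous derivations, and for most applications one needs a subring on which calculus is possible. For the cyclotomic tower this role is played by the Robba ring (cf. \cite{CC98, Ber02}). When $\Gal(K_\infty/K)$ is a $p$-adic Lie group, the natural candidate is the subring of \emph{locally analytic vectors} (cf. \cite{BC16, Ber16}), and the problem is to find out what this subring is.

Berger computed it for the cyclotomic and Lubin--Tate towers in \cite{Ber16}, and Gao and Poyeton for the false Tate tower in \cite{GP21}. Porat \cite{Por24} organized the locally analytic vectors into a sheaf on the curve, and showed that equivariant vector bundles descend to this sheaf when the tower contains the cyclotomic one. Much less is known for other towers, cf. \cite{Poy1, Poy2}. Gao, Porat and Poyeton \cite[\S 1.1]{GPP26} single out the computation for a general tower as the eventual goal, and they solve the analogous problem for $\mathbf{B}_{\mathrm{dR}}^+$, that is, on the formal neighbourhood of one point of the curve. In this paper, we determine the sheaf of locally analytic vectors for every tower and at every point.

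We now set up the statements.

\begin{notation}\label{nota main}
Let $K_\infty/K$ be an infinitely ramified Galois extension such that $\Gamma:=\Gal(K_\infty/K)$ is a $p$-adic Lie group of dimension $d$. For a closed interval $I\subset(0,+\infty)$, let $Y^I:=\cM(\Bt^I_{K_\infty})$ be the Berkovich spectrum, and let $Y:=\cup_I Y^I$. Let $\cO^\la$ be the sheaf of $\Gamma$-locally analytic functions on $Y$ (cf. \S\ref{subsec la}). For $k\in\Z$, let $\infty_k\in Y$ be the point given by $\theta\circ\varphi^{-k}$.

We write $\cH(z)$ for the completed residue field of a point $z$. If $z$ lies on a $\Qp$-analytic space $X$ and $E$ is an algebraic extension of $\cH(z)$, then $\cO_{X,z}(E)$ denotes the ind-\'etale extension of the henselian ring $\cO_{X,z}$ that corresponds to $E$ (cf. \S\ref{subsec germs}).
\end{notation}

\begin{defn}\label{defn chart}
Let $x=(x_1,\dots,x_d)$ be a tuple of local sections of $\cO^\la$. Let $\Jac(x)$ be the linear map $\xi\mapsto\xi(x)$ on $\Lie\Gamma$, viewed as a $d\times d$-matrix of functions. We call $x$ a \emph{chart} if $\det\Jac(x)$ has a simple zero at each $\infty_k$ in the domain of $x$, and has no other zero.
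\end{defn}

\begin{thm}\label{thm stalk}
Let $y\in Y$.
\begin{enumerate}
\item There exists a chart on a neighbourhood of $y$.
\item Let $x$ be any such chart, let $z:=x(y)\in\A^d$, and let $E$ be the algebraic closure of $\cH(z)$ in $\cH(y)$. Then $E$ is dense in $\cH(y)$, and evaluation at $x$ induces an isomorphism
$$\cO_{\A^d,z}(E)\simeq\cO^\la_y.$$
\end{enumerate}
\end{thm}

For the cyclotomic tower, $E/\cH(z)$ is in general infinite; this is why all the Frobenius inverses of the Robba ring occur in \cite{Ber16}. It turns out that this phenomenon is confined to one-dimensional inertia.

\begin{thm}\label{thm embed}
The following are equivalent.
\begin{enumerate}
\item The inertia subgroup of $\Gamma$ has dimension at least $2$.
\item Every point of $Y$ has a compact neighbourhood $U$ with an injective morphism $\iota:U\to X$ to a smooth $\Qp$-analytic space of dimension $d$, such that $\iota^{-1}\cO_X=\cO^\la$ on the interior of $U$.
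\end{enumerate}
\end{thm}

\begin{thm}\label{thm global}
Suppose that $K_\infty$ contains $K(\mu_{p^\infty})$, and that the inertia subgroup of $\Gamma$ has dimension at least $2$. For each $I$, there exist a closed annulus $\mathcal{A}$ over a finite unramified extension of $\Qp$ and an embedding of $Y^I$ onto a compact subset $Z\subset\mathcal{A}\times\A^{d-1}$, such that
$$(\Bt^I_{K_\infty})^\la=\varinjlim_{W\supset Z}\cO(W),$$
where $W$ runs through the open neighbourhoods of $Z$.
\end{thm}

\begin{rem}
\begin{enumerate}
\item Already for the false Tate tower, Thm. \ref{thm global} says more than the known description. In \cite[\S 5]{GP21}, as in \cite[\S 5]{Ber16}, a locally analytic vector is a power series whose coefficients lie somewhere in an infinite tower of one-variable rings. By Thm. \ref{thm global}, a fixed set of $d$ functions suffices. For instance, all the $[\varepsilon^{1/p^m}]$ are analytic functions of these $d$ functions near $Z$.
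\item In the local models, $\Lie\Gamma$ becomes a basis of the logarithmic vector fields along a smooth divisor, cf. Cor. \ref{cor log}.
\item For towers which do not contain $K(\mu_{p^\infty})$, our results are local on $Y$. The pro-analytic vectors in the extended Robba ring of $K_\infty$ are the sections of $\cO^\la$ near one end of $Y$, so we describe the sheaf whose sections they are. We do not prove that a chart exists on a whole annulus, nor that $(\Bt^I_{K_\infty})^\la$ is dense in $\Bt^I_{K_\infty}$.
\item According to \cite[\S 1.1]{GPP26}, forthcoming work of Ansch\"utz, Le Bras, Rodr\'iguez Camargo and Scholze treats derived locally analytic vectors for general towers. We have not seen that work.
\end{enumerate}
\end{rem}

\subsection{Strategy of proof}

Let $L:=K_\infty(\mu_{p^\infty})$. Over $L$, the theorem of Cherbonnier and Colmez provides coordinates, and we expand locally analytic vectors in these coordinates. This part follows the method of \cite[\S 4]{BC16}, \cite[\S 5]{Ber16} and \cite[\S 5]{GP21}.

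To return to $K_\infty$, we need the functions killed by the vector field $\nabla$ of $\Gal(L/K_\infty)$. At a general point of a Berkovich space, even a nonvanishing vector field need not have any nonconstant first integral. We show that it has a full set of them, \'etale locally, provided it does not induce a continuous derivation of the completed residue field. The residue fields of the curve have no such derivations. It therefore suffices to show that they are already the residue fields of an analytic space of finite type.

This is the main step (Prop. \ref{prop sep}). Two nearby geometric points of the curve give two embeddings of the tilt of $L$, and hence two values for each coordinate along an entire Fargues--Fontaine curve. Up to an error of second order, their difference is a global section of the modification of $\Lie\Gamma\otimes\cO$ along the Sen operator. By a theorem of Sen, this operator is not proportional to a $\Qp$-rational vector when the inertia group has dimension at least two. It follows that a nonzero section of the modification vanishes nowhere, and so the two points have different coordinates. The idea of using sections of modified bundles as tangent vectors is known from the study of infinite level moduli spaces (cf. \cite{IW20}). Here we need a quantitative form of it, which we prove directly.

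\subsection{Structure of the paper}
In \S\ref{sec prelim}, we recall the period rings and prove the result on first integrals. In \S\ref{sec cyc}, we compute the locally analytic vectors over $L$. In \S\ref{sec sep}, we show that charts separate nearby points, and deduce Thm. \ref{thm global}. In \S\ref{sec descent}, we descend from $L$ to $K_\infty$ and prove Thm. \ref{thm stalk} and Thm. \ref{thm embed}.

\subsection{Notations}

\subsubsection{Fields and groups}
For a field $M\subset\overline{K}$, let $M_\cyc:=M(\mu_{p^\infty})$, and let $\chi$ be the cyclotomic character. With $L=K_\infty K_\cyc$ as above, put
$$G:=\Gal(L/K),\quad N:=\Gal(L/K_\cyc),\quad\Delta:=\Gal(L/K_\infty),\quad n:=\dim G.$$
The group $\Delta$ is central in $G$ and has dimension $0$ or $1$. We denote the projection $\Lie G\to\Lie\Gamma$ by $\xi\mapsto\overline{\xi}$. We are free to replace $K$ by a finite extension inside $K_\infty$.

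\subsubsection{Spaces and points}
Analytic spaces are Berkovich spaces over $\Qp$, and smooth spaces have no boundary. All intervals have rational endpoints. The letter $C$ denotes a varying complete algebraically closed extension of $\Qp$. A $C$-point of $\cM(B)$ is a continuous $\Qp$-algebra homomorphism $B\to C$. Given a finite set $S\subset B$ and $\epsilon>0$, two homomorphisms $j,j'$ from $B$ to a Banach algebra are \emph{$(S,\epsilon)$-close} if $|j(s)-j'(s)|\le\epsilon$ for all $s\in S$.

\section{Period rings and analytic germs}\label{sec prelim}

In this section, we collect the known facts that we need, and then prove two lemmas about local rings.

\subsection{The rings $\Bt^I$}\label{subsec rings}

Let $F$ be a perfectoid field of characteristic $p$, with a pseudo-uniformizer $\varpi$. For $r>0$, the formula
$$\Big|\sum_k p^k[a_k]\Big|_r:=\sup_k p^{-k}|a_k|^{1/r}$$
defines a multiplicative norm on $W(\cO_F)[1/p,1/[\varpi]]$. For $I=[r,r']$, let $\Bt^I(F)$ be the completion for $|\cdot|_I:=\max(|\cdot|_r,|\cdot|_{r'})$. The Frobenius is an isometry $\varphi:\Bt^I(F)\to\Bt^{pI}(F)$. If $M\subset\overline K$ has perfectoid completion, we normalize the tilt by $|p^\flat|=p^{-1}$, and we put $\Bt^I_M:=\Bt^I(\widehat M^\flat)$ and $Y^I_M:=\cM(\Bt^I_M)$. The ring of functions on a rational subset $U$ is written $\Bt(U)$. As usual, $t=\log[\varepsilon]\in\Bt^I_L$. We use the following standard facts, cf. \cite{FF18, Ked16, KL15}.

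\begin{enumerate}
\item[(a)] The rings $\Bt(U)$ are uniform and satisfy the sheaf axiom for finite rational covers. We give them the spectral norm. They are regular of dimension one. On $Y_L$, the element $t$ is a non-zero-divisor; its zeros are the points $\infty_k$, which are simple zeros and have residue field $\widehat L$.
\item[(b)] A $C$-point $y$ of $\cM(\Bt^I(F))$ determines a continuous embedding $j:F\to C^\flat$ with $y([a])=j(a)^\sharp$, and it is determined by $j$.
\item[(c)] Suppose $M'/M$ is Galois with group $H$, and let $U'\subset Y^I_{M'}$ be the preimage of a rational subset $U\subset Y^I_M$. Then $U=U'/H$, the map $U'(C)\to U(C)$ is an $H$-torsor, and $\Bt(U')^H=\Bt(U)$. The elements of $\Bt(U')$ with open stabilizer in $H$ are dense.
\end{enumerate}

By (a), a tuple $x$ is a chart if and only if the pullback of $\det\Jac(x)$ to $Y_L$ is $t$ times a unit.

\subsection{Locally analytic vectors}\label{subsec la}

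Fix a uniform open subgroup of $G$, and let $G_l$ be its subgroup of $p^l$-th powers. A rational subset $U\subset Y_L^I$ is stable under $G_l$ for $l\gg0$. By \cite[\S 2]{BC16}, the $G_l$-analytic vectors form a Banach algebra $\Bt(U)^{G_l\dan}$, on which $\Lie G$ acts by bounded derivations. For a fixed $f$ the norm $\|f\|_{G_l}$ decreases with $l$, and it equals $|f|$ for $l\gg0$. The inverse of a locally analytic unit is locally analytic. It follows that a continuous homomorphism from an affinoid algebra to $\Bt(U)$ which sends a set of affinoid generators into $\Bt(U)^\la$ factors continuously through some $\Bt(U)^{G_l\dan}$. So we may evaluate analytic functions at locally analytic vectors, and the chain rule holds.

The same applies to $\Gamma$ and $Y$. By \S\ref{subsec rings}(a), local analyticity can be tested on a finite rational cover. We thus get a sheaf $\cO^\la$ on $Y^I$, with global sections $(\Bt^I_{K_\infty})^\la$ and with stalks $\cO^\la_y=\varinjlim\Bt(U)^\la$, where $U$ runs through the rational neighbourhoods of $y$. Over the interiors of the $Y^I$, these glue to a sheaf on $Y$.

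\begin{thm}[Sen, Berger--Colmez]\label{thm Sen}
There is an element $\Theta\in\widehat L\otimes_{\Qp}\Lie G$ (the Sen operator) such that:
\begin{enumerate}
\item the smallest $\Qp$-subspace $\mathfrak a\subset\Lie G$ with $\Theta\in\widehat L\otimes\mathfrak a$ is the Lie algebra of the inertia subgroup;
\item $\Theta$ acts as zero on $\widehat L^\la$.
\end{enumerate}
\end{thm}
\begin{proof}
See \cite[Thm. 11, Thm. 12]{Sen80} and \cite[Prop. 6.3]{BC16}.
\end{proof}

In particular $\overline\Theta\neq0$. If the inertia subgroup of $\Gamma$ has dimension at least $2$, then $\overline\Theta$ is not proportional to any element of $\Lie\Gamma$.

\subsection{Germs and first integrals}\label{subsec germs}

Let $z$ be a point of a good analytic space $X$. By \cite[Thm. 2.1.5, Thm. 3.4.1]{Brk93}, the ring $\cO_{X,z}$ is henselian, and finite \'etale germs $(X',z')\to(X,z)$ correspond to finite extensions of $\cH(z)$. For an algebraic extension $E/\cH(z)$, the ring $\cO_{X,z}(E)$ is the union of the $\cO_{X',z'}$ attached to the finite subextensions. We also use the Ax--Sen--Tate theorem \cite{Ax70}: if $k$ is a complete extension of $\Qp$ and $H$ is a closed subgroup of $\Gal(\overline k/k)$, then $\overline k^H$ is dense in the $H$-invariants of $\widehat{\overline k}$. Consequently, every closed subfield of $\widehat{\overline k}$ containing $k$ is the completion of an algebraic extension of $k$.

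\begin{defn}
An analytic vector field $\nabla$ on a smooth germ $(W,w)$ is \emph{unbounded} if there is no continuous derivation $D$ of $\cH(w)$ such that $D(h(w))=(\nabla h)(w)$ for all $h\in\cO_{W,w}$.
\end{defn}

An unbounded vector field does not vanish at $w$, and it stays unbounded on finite \'etale germs over $(W,w)$.

\begin{lem}\label{lem integrals}
Let $\nabla$ be an unbounded vector field on a smooth germ $(W,w)$ of dimension $d+1$.
\begin{enumerate}
\item On some finite \'etale germ over $(W,w)$, there are $d$ functions killed by $\nabla$ whose differentials are independent.
\item Suppose $x\in\cO_{W,w}^d$ is killed by $\nabla$ and has independent differentials at $w$. Let $z:=x(w)$, and let $E$ be the algebraic closure of $\cH(z)$ in $\cH(w)$. Then $E$ is dense in $\cH(w)$, and $\cO_{W,w}^{\nabla=0}=\cO_{\A^d,z}(E)$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider Item (1). Let $V$ be a small affinoid neighbourhood of $w$, and choose $\rho>0$ such that $\rho^k\|\nabla^k/k!\|\to0$ on $\cO(V)$. Then $\Phi^*h:=\sum_k s^k\nabla^kh/k!$ defines a flow $\Phi:V\times\{|s|\le\rho\}\to V$. If we had $\rho|\nabla h(w)|\le|h(w)|$ for all $h\in\cO(V)$, then $\nabla$ would induce a bounded derivation of $\cH(w)$. So there is an $h$ with $|h(w)|<\rho|\nabla h(w)|$. By the Newton polygon, the power series $\Phi^*h(w,s)$ has a zero $s_0$ with $|s_0|<\rho$. This series has finitely many critical values, so after adding a small constant to $h$ we may assume that the zero is simple. The zero locus $W'$ of $\Phi^*h$ is then \'etale over $W$ at $w':=(w,s_0)$.

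The vector field $\nabla-\partial/\partial s$ kills $\Phi^*g$ for every $g\in\cO(V)$. Hence it is tangent to $W'$, where it is the lift of $\nabla$. Since $\Phi(\cdot,s_0)$ is an automorphism, the differentials of the $\Phi^*g$ at $w'$ span the whole annihilator of $\nabla-\partial/\partial s$. Their restrictions to $W'$ therefore span a space of dimension $d$.

Consider Item (2). Choose $v$ such that $(x,v):W\to\A^{d+1}$ is \'etale near $w$. Then $\nabla$ is a unit times $\partial:=\partial/\partial v$, so $\partial$ is unbounded. Put $k:=\cH(z)$, and let $r$ be the distance from $v(w)$ to $\overline k$ in a completed algebraic closure of $\cH(w)$. Suppose $r>0$. By factoring polynomials, we see that $d/dv$ has norm at most $1/r$ on $k(v(w))$. It extends to a continuous derivation of $\cH(w)$, which is finite over the completion of $k(v(w))$. This derivation is compatible with $\partial$ on $x$ and $v$, hence on all of $\cO_{W,w}$, which is a contradiction. So $r=0$, and $E$ is dense by the Ax--Sen--Tate theorem.

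The ring $\cO_{\A^d,z}(E)$ embeds in $\cO_{W,w}$, and it is killed by $\partial$ because it is ind-\'etale over $\cO_{\A^d,z}$. Conversely, suppose $\partial f=0$. Shrink $W$ so that $f$ is defined on $W$ and $(x,v)$ is \'etale, and let $V\subset W$ be an affinoid neighbourhood of $w$. By density, there are a finite \'etale germ $(X,z')$ over $(\A^d,z)$ with $\cH(z')\subset E$, and a function $a\in\cO_{X,z'}$, such that $|v-a|(w)$ is as small as we wish. On a smaller neighbourhood $V_1$ of $w$, the formula
$$\pi^*g:=\sum_{i\ge0}(a-v)^i\,\partial^ig/i!$$
then defines a morphism $\pi:V_1\to V$, with $\pi^*x=x$, $\pi^*v=a$ and $\pi^*f=f$. So $\pi$ factors through $X':=X\times_{\A^{d+1}}W$, where $X$ maps to $\A^{d+1}$ by $(x,a)$. Thus $f$ is the pullback of a function on $X'$. Since $X'$ is \'etale over $\A^d$, we get $f\in\cO_{\A^d,z}(E)$.
\end{proof}

\begin{lem}\label{lem invariants}
Let a profinite group $H$ act on a local $\mathbb{Q}$-algebra $R$ with open stabilizers, and suppose that it acts faithfully on the residue field. Then any derivation from $R$ to an $R$-module which vanishes on $R^H$ is zero.
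\end{lem}
\begin{proof}
Let $k$ be the residue field, and let $H_1\subset H$ be open and normal. By averaging, the local ring $R^{H_1}$ has residue field $k^{H_1}$, on which $H/H_1$ acts faithfully. So $R^{H_1}$ is a finite \'etale Galois extension of $R^H$. Finally, $R$ is the union of the $R^{H_1}$.
\end{proof}

\section{Locally analytic vectors over the cyclotomic tower}\label{sec cyc}

In this section, we fix $I$ and compute the $G$-locally analytic vectors on $Y^I_L$.

\subsection{The one-variable rings}\label{subsec R}

For a finite extension $M/\Qp$ and for $m\gg0$, let $R_{M,m}\subset\Bt^I_{M_\cyc}$ be the image under $\varphi^{-m}$ of the imperfect period ring of $M$ on the interval $p^mI$, as used in the theory of $(\varphi,\Gamma)$-modules. Put $q_m:=[\varepsilon^{1/p^m}]$. We recall the following from \cite[\S\S 6--8]{Col08} and \cite[\S 4]{BC08}, for $m$ large in terms of $M$ and $I$.

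\begin{enumerate}
\item[(a)] $R_{M,m}$ is the ring of functions on a closed annulus over a finite unramified extension of $\Qp$. For $M=\Qp$, the coordinate is $q_m-1$.
\item[(b)] $R_{M,m}$ is finite \'etale over $R_{\Qp,m}$, and $R_{M,m+1}=R_{M,m}[q_m^{1/p}]$.
\item[(c)] As a topological $R_{M,m}$-module, $\Bt^I_{M_\cyc}$ is the completed direct sum of the $R_{M,m}\cdot q_m^i$ for $i\in\Z[1/p]\cap[0,1)$.
\end{enumerate}

Fix $m_0\gg0$ and put $T:=q_{m_0}-1$. Let $\alpha=(M,m)$ run through the directed set of pairs in which $M\subset L$ is finite Galois over $K$ and $m\ge m_0$ is large. The rings $R_\alpha$ consist of locally analytic vectors (cf. \cite[\S 4.1]{Ber02}), they are finite \'etale over the annulus with coordinate $T$, and their union is dense in $\Bt^I_L$. So $Y^I_L=\varprojlim\cM(R_\alpha)$, and each rational $U\subset Y^I_L$ is the preimage of a rational subset of $\cM(R_\alpha)$ for large $\alpha$. We write $R_\alpha(U)$ for the ring of the latter.

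\begin{lem}\label{lem decomplete}
Let $U\subset Y_L^I$ be rational and let $l\gg0$. There is an $\alpha$ such that every element of $\Bt(U)^{G_l\dan}$ killed by $\Lie N$ belongs to $R_\alpha(U)$.
\end{lem}
\begin{proof}
The argument is the usual one of Tate and Sen. All these elements are fixed by one open subgroup of $N$, which we may take to be $\Gal(L/M_\cyc)$. Enlarging $M$ and $m$, we get from \S\ref{subsec rings}(c) and \S\ref{subsec R}(c) that they lie in $\widehat\oplus_i Aq^i$, where $A:=R_{M,m}(U)$ and $q:=q_m$. Give this sum the supremum norm. For $k\ge1$, let $X_k$ be the sum of the $Aq^i$ with $v_p(i)=-k$.

Choose $g\in G_l\cap\Gal(L/M)$ with $k_0:=v_p(\chi(g)-1)$ finite and at least $2$. The projection to $X_k$ is continuous and commutes with $g$. So it suffices to show that $X_k$ contains no nonzero $g^{\Zp}$-analytic vector when $k\gg0$. Let $\gamma:=g^{p^{k-k_0}}$. For $aq^i\in X_k$ we have
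$$(\gamma-1)(aq^i)=\big((q^{c}-1)a+q^{c}(\gamma a-a)\big)q^i,\quad\text{where } c=i(\chi(\gamma)-1)\in\Zp^\times.$$
The element $q-1$ is a unit of $A$, and $(q^c-1)/(q-1)$ is a unit of $\Zp[\![q-1]\!]$. The norm of $\gamma-1$ on $A$ tends to $0$ as $k\to\infty$. Hence there is $\kappa>0$ such that $|(\gamma-1)v|\ge\kappa|v|$ on $X_k$ for all $k\gg0$. If $v\in X_k$ is analytic, we apply this to the Taylor coefficients of $a\mapsto g^av$, and we obtain
$$\kappa\|v\|\le\|(\gamma-1)v\|\le p^{k_0-k}\|v\|$$
for the analytic norm. So $v=0$ when $k$ is large.
\end{proof}

\subsection{Coordinates and power series expansions}

\begin{lem}\label{lem coord}
Let $\xi_1,\dots,\xi_{n-1}$ be a basis of $\Lie N$. There exist $b_1,\dots,b_{n-1}\in(\Bt^I_L)^\la$ such that the matrix $(\xi_ib_j)$ is invertible. The tuple $x:=(T,b_1,\dots,b_{n-1})$ is a chart on $Y_L^I$ for the tower $L/K$.
\end{lem}
\begin{proof}
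By Ado's theorem and induction from an open subgroup, $G$ has a finite dimensional $\Qp$-representation $\rho$ such that $d\rho$ is injective. By \cite{CC98}, the $(\varphi,\Gamma)$-module of $\rho$ is overconvergent, and the action on it is locally analytic by \cite[\S 5.1]{Ber02}. Apply $\varphi^{-m}$ to a basis, with $m\gg0$. We get an invertible matrix $P$ over $\Bt^I_L$ such that $g(P)=\rho(g)^{-1}PU_g$, where $g\mapsto U_g$ is locally analytic and $U_g=1$ for $g\in N$. In particular, $P$ is locally analytic.

Let $P_0$ be a matrix over some $R_\alpha$ which is very close to $P^{-1}$, and put $Q:=PP_0$. Then $\xi_iQ=-d\rho(\xi_i)Q$. Choose $\Qp$-linear forms $\lambda_j$ on matrices with $\lambda_j(-d\rho(\xi_i))=\delta_{ij}$, and put $b_j:=\lambda_j(Q)$. Then $(\xi_ib_j)$ is close to the identity. Finally, $\xi(T)=d\chi(\xi)p^{-m_0}(1+T)t$ for all $\xi\in\Lie G$, so $\det\Jac(x)$ is $t$ times a unit.
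\end{proof}

Put $X_\alpha:=\cM(R_\alpha)\times\A^{n-1}$. The inclusion of $R_\alpha$ and the tuple $b$ define a map $Y^I_L\to X_\alpha$, which we write as $y\mapsto y_\alpha$.

\begin{prop}\label{prop series}
\begin{enumerate}
\item Let $U\subset Y^I_L$ be rational and let $f\in\Bt(U)^\la$. There exist $\alpha$, an integer $s$, and $\beta\in R_\alpha^{n-1}$ with $|b-\beta|<p^{-s}$, such that
$$f=\sum_{k\in\mathbb{N}^{n-1}}f_k(b-\beta)^k,\quad\text{with } f_k\in R_\alpha(U)\text{ and }p^{s|k|}f_k\to0.$$
\item For $y\in Y^I_L$, we have $\cO^\la_y=\varinjlim_\alpha\cO_{X_\alpha,y_\alpha}$, and $\cup_\alpha\cH(y_\alpha)$ is dense in $\cH(y)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\partial_j\in(\Bt^I_L)^\la\otimes\Lie N$ be defined by $\partial_jb_i=\delta_{ij}$. These derivations commute, because their brackets lie in the same module and kill $b$. For $l\gg0$, they are bounded on $\Bt(U)^{G_l\dan}$, and this space contains $f$. So there is an $s$ such that $p^{s|k|}\partial^kf/k!\to0$ for $\|\cdot\|_{G_l}$. Choose $\beta$ in some $R_\alpha^{n-1}$ with $|b-\beta|<p^{-s}$, and then increase $l$ so that $\|b-\beta\|_{G_l}<p^{-s}$. Put
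$$f_k:=\sum_{i\in\mathbb{N}^{n-1}}(\beta-b)^i\,\frac{\partial^{k+i}f}{k!\,i!}.$$
Then $p^{s|k|}f_k\to0$ in $\Bt(U)^{G_l\dan}$, and $f=\sum f_k(b-\beta)^k$. Since $\partial_j\beta=0$, we have $\partial_jf_k=0$ for all $j$. Item (1) now follows from Lem. \ref{lem decomplete}.

Consider Item (2). The density is clear. Evaluation maps $\varinjlim\cO_{X_\alpha,y_\alpha}$ to $\cO^\la_y$ by \S\ref{subsec la}, and it is onto by Item (1). If $F\in\cO_{X_\alpha,y_\alpha}$ has image $f$, then the chain rule reads
\begin{equation}\label{eq chain}
\xi(f)=\frac{\partial F}{\partial x}\cdot\Jac(x)\,\xi,\quad\xi\in\Lie G.
\end{equation}
Suppose $f=0$. Since $\det\Jac(x)$ is a non-zero-divisor, the first partial derivatives of $F$ also map to $0$. By induction, all derivatives of $F$ vanish at $y_\alpha$, and so $F=0$.
\end{proof}

By \eqref{eq chain}, the partial derivatives $\partial f/\partial x$ of any $f\in\Bt(U)^\la$ are well-defined elements of $\Bt(U)^\la$. We will need Taylor's formula in the following form.

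\begin{lem}\label{lem taylor}
Let $U\subset Y^I_L$ be rational and let $f\in\Bt(U)^\la$. There exist $(S,\epsilon)$ and $\kappa$ with the following property. If $j,j'$ are $(S,\epsilon)$-close contractive homomorphisms from $\Bt(U)$ to a commutative $\Qp$-Banach algebra, and $\delta:=j'(x)-j(x)$, then
$$|j'(f)-j(f)-j(\partial f/\partial x)\cdot\delta|\le\kappa|\delta|^2.$$
\end{lem}
\begin{proof}
By Prop. \ref{prop series}(1), $f$ comes from an affinoid algebra $A$ such that $\Omega^1_A$ is free on $dx$. Let $S$ be a set of affinoid generators of $A$. For $a\in A$ put $\sigma_a:=1\otimes a-a\otimes1\in A\widehat\otimes A$. The $\sigma_s$ with $s\in S$ generate the ideal of the diagonal. Hence $\sigma_a-(\partial a/\partial x\otimes1)\sigma_x$ is a quadratic form in the $\sigma_s$ with coefficients in $A\widehat\otimes A$. Apply $j\otimes j'$, and let $\mu:=\max_{s\in S}|j'(s)-j(s)|$. Taking $a\in S$ gives $\mu\le\kappa_1\max(|\delta|,\mu^2)$, where $\kappa_1$ does not depend on $j,j'$. So $\mu\le\kappa_1|\delta|$ as soon as $\mu<1/\kappa_1$. Taking $a=f$ gives the result.
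\end{proof}

\section{Separation of points}\label{sec sep}

In this section, we prove that a chart separates nearby geometric points when the inertia subgroup has dimension at least two.

\subsection{Approximate eigenvectors of Frobenius}

Let $J=[r_0,r_1]$ with $r_1>pr_0$, and put $J':=J\cap pJ=[pr_0,r_1]$. Let $\Omega$ be an algebraically closed perfectoid field of characteristic $p$. A \emph{classical point} $c$ of $\Bt^J(\Omega)$ is an untilt of $\Omega$ in characteristic $0$ for which $|a^\sharp|=|a|^{1/r}$ with $r\in J$. We write $u\mapsto u(c)$ for the associated contractive homomorphism to the untilt. An element $u\in\Bt^J(\Omega)$ with $\varphi(u)=pu$ on $J'$ extends by Frobenius to all intervals. By the fundamental exact sequence \cite[Thm. 6.4.1]{FF18}, those such $u$ which vanish at $c$ form a line $\Qp\cdot t_c$.

\begin{lem}\label{lem eigen}
There is a constant $\kappa$, depending only on $J$, with the following property. For all $\Omega$ and $c$, and all $u\in\Bt^J(\Omega)$, there exists $\lambda\in\Qp$ such that
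$$|u-\lambda t_c|_J\le\kappa\max\big(|\varphi(u)-pu|_{J'},\,|u(c)|\big).$$
\end{lem}
\begin{proof}
We first show that each $e\in\Bt^{J'}(\Omega)$ equals $\varphi(u_1)-pu_1$ for some $u_1$ with $|u_1|_J\le\kappa_1|e|_{J'}$. Since $e$ is a convergent sum of terms $p^k[a]$ of norm at most $|e|_{J'}$, we may assume $e=[a]$. If $|a|\ge p^{-1}$, take $u_1=\sum_{k\ge1}p^{k-1}\varphi^{-k}(e)$, and note that
$$|\varphi^{-k}(e)|_J\le\max(1,|a|^{1/(pr_0)})\le p^{1/r_1}|e|_{J'}.$$
If $|a|<p^{-1}$, take $u_1=-\sum_{k\ge0}p^{-k-1}\varphi^k(e)$, and note that
$$|p^{-k-1}\varphi^k(e)|_J\le p^{k+1-(p^k-1)/r_1}|e|_{J'}.$$

We may therefore assume that $\varphi(u)=pu$. It remains to find $u_2$ with $\varphi(u_2)=pu_2$, $u_2(c)=u(c)$ and $|u_2|_J\le\kappa_2|u(c)|$. We may suppose $u(c)\neq0$, and after scaling by $\Qp^\times$, that $p^{-3}<|u(c)|\le p^{-2}$. Choose $a\in\Omega$ with $a^\sharp=\exp(u(c))$. Then $|a-1|\le p^{-r_0}$, and hence
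\begin{equation}\label{eq teich}
|[a]-1|_J\le\max(p^{-1},p^{-r_0/r_1})<1.
\end{equation}
So we can take $u_2=\log[a]$.
\end{proof}

\subsection{Charts separate nearby points}

\begin{prop}\label{prop sep}
Suppose that the inertia subgroup of $\Gamma$ has dimension at least $2$. Let $U\subset Y^I$ be rational, and let $f$ be a chart on $U$. There exist a finite set $S\subset\Bt(U)$ and $\epsilon>0$ such that, for every $C$, any two $(S,\epsilon)$-close points $y,y'\in U(C)$ with $y(f)=y'(f)$ are equal.
\end{prop}

\begin{proof}
Let $U'\subset Y^I_L$ be the preimage of $U$. Choose $J=[r_0,r_1]$ containing $I$ and $1$, with $r_1>pr_0$, and let $x=(T,b)$ be the chart on $Y_L^J$ given by Lem. \ref{lem coord}. Below, ``close'' means $(S,\epsilon)$-close for a pair $(S,\epsilon)$ which we strengthen finitely many times. Neither this pair nor the constants in $O(\cdot)$ depend on $C$, $y$ or $y'$.

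\textbf{Step 0:} \emph{lifting to $U'$.}
We claim that close points of $U$ have close lifts to $U'$. By \S\ref{subsec rings}(c), it suffices to check this on finitely many functions $g_i$ fixed by an open subgroup $\Delta_0\subset\Delta$. Choose any lifts, still written $y,y'$. The polynomial
$$P:=\prod_{\sigma\in\Delta/\Delta_0}\Big(Z_0-\sum_iZ_i\,\sigma(g_i)\Big)$$
has coefficients in $\Bt(U)$. The substitution $Z_0=\sum Z_i\,y(g_i)$ kills $y(P)$, so it gives $y'(P)$ a small Gauss norm. Hence one factor is small, which means that $y$ and $y'\circ\sigma$ are close on the $g_i$ for some $\sigma$. From now on, $y,y'$ are close points of $U'(C)$ with $y(f)=y'(f)$, and we must show that they are in one $\Delta$-orbit.

\textbf{Step 1:} \emph{the displacement.}
Let $j,j':\widehat L^\flat\to\Omega:=C^\flat$ be the embeddings attached to $y,y'$, and normalize the norm of $\Omega$ so that $j$ is an isometry. The untilt $C$ is a classical point $c$ of $\Bt^J(\Omega)$. Let $0\neq a\in\widehat L^\flat$ and $k\ge0$. If $y,y'$ are close, then $y'([a^{1/p^k}])/y([a^{1/p^k}])\in1+p\cO_C$. So $[j'(a)/j(a)]$ is the $p^k$-th power of an element satisfying \eqref{eq teich}, and it is uniformly near $1$ when $k$ is large. Taking for $a$ a pseudo-uniformizer shows that $j'$ is an isometry as well. Since the Teichm\"uller elements span a dense subspace, the induced isometries $j,j':\Bt^J_L\to\Bt^J(\Omega)$ are as close as we wish; the same holds for $J'$. Put
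$$\delta:=j'(x)-j(x)\in\Bt^J(\Omega)^n,\qquad e:=|\delta|_J^2.$$
Note that $\delta(c)=y'(x)-y(x)$.

We claim that $\delta=0$ implies $y=y'$. By Lem. \ref{lem coord}, there is $\alpha=(M,m)$ such that no nontrivial element of $\Gal(L/M_\cyc)$ fixes $b$. If $\delta=0$, then $j=j'$ on $R_\alpha$, by Lem. \ref{lem taylor} applied to generators of $R_\alpha$. Also $j(\varepsilon)=j'(\varepsilon)$, because $j(T)=j'(T)$. By \S\ref{subsec R}(c), $j$ and $j'$ agree on the tilt of $\widehat{M}_\cyc$. So $j'=j\circ\sigma$ with $\sigma\in\Gal(L/M_\cyc)$. Since $\sigma$ fixes $b$, it is trivial.

\textbf{Step 2:} \emph{an approximate eigenvector.}
The matrices $\Adj(x):=t\Jac(x)^{-1}$ and $\Adj(f):=t\Jac(f)^{-1}$ have entries in $\Bt^J_L$ and $\Bt(U')$ respectively. Put
$$u:=j(\Adj(x))\cdot\delta\in\Bt^J(\Omega)\otimes\Lie G,$$
so that
\begin{equation}\label{eq Ju}
j(\Jac(x))\cdot u=j(t)\,\delta.
\end{equation}
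Since $\varphi$ commutes with $G$, the tuple $\varphi(x)$ is locally analytic on $Y_L^{J'}$, and \eqref{eq chain} gives $\varphi(\Jac(x))=(\partial\varphi(x)/\partial x)\Jac(x)$. As $\varphi(t)=pt$, this means
$$\varphi(\Adj(x))\cdot\partial\varphi(x)/\partial x=p\Adj(x).$$
Lem. \ref{lem taylor} applied to $\varphi(x)$ gives $\varphi(\delta)=j(\partial\varphi(x)/\partial x)\,\delta+O(e)$. Therefore
\begin{equation}\label{eq eigen}
|\varphi(u)-pu|_{J'}=O(e).
\end{equation}
Next, apply Lem. \ref{lem taylor} to $f$ and to the pair $y,y'$. Since $y(f)=y'(f)$, we get
\begin{equation}\label{eq df}
y(\partial f/\partial x)\cdot\delta(c)=O(e).
\end{equation}
By \eqref{eq chain}, $\Jac(f)\overline\xi=(\partial f/\partial x)\Jac(x)\xi$ for $\xi\in\Lie G$. Multiplying by the adjugates and cancelling $t$, we see that the projection of $\Adj(x)$ to $\Lie\Gamma$ is $\Adj(f)\cdot\partial f/\partial x$. So \eqref{eq df} implies
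\begin{equation}\label{eq uc}
\overline u(c)=O(e).
\end{equation}

\textbf{Step 3:} \emph{using the Sen operator.}
At a zero $\infty_k$ of $t$, the matrices $\Jac(x)$ and $\Jac(f)$ have corank one wherever they are defined, because their determinants have simple zeros. By Thm. \ref{thm Sen}(2), their kernels are spanned by $\Theta$ and $\overline\Theta$ respectively. By our hypothesis, $\overline\Theta$ is not proportional to a nonzero $\xi\in\Lie\Gamma$. In particular, $\xi(f)$ vanishes at no point of $U$. By compactness of $U$ and of the unit sphere of $\Lie\Gamma$, there is $\kappa>0$ such that
\begin{equation}\label{eq irr}
|\xi\wedge\overline\Theta|\ge\kappa|\xi|\quad\text{and}\quad|y(\xi f)|\ge\kappa|\xi|,\quad\text{for all }\xi\in\Lie\Gamma\text{ and all } y.
\end{equation}

The embedding $j$ and the untilt $\widehat L$ determine a classical point $\infty$ of $\Bt^J(\Omega)$ above $\infty_0$, and we may take $t_\infty=j(t)$. By \eqref{eq Ju}, we have $u(\infty)=\lambda\Theta$ for a scalar $\lambda$. By \eqref{eq eigen}, \eqref{eq uc} and Lem. \ref{lem eigen} at the point $c$, we have $\overline u=t_c\,\xi+O(e)$ for some $\xi\in\Lie\Gamma$. Evaluating at $\infty$ gives
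$$\lambda\overline\Theta=t_c(\infty)\,\xi+O(e).$$
Take the wedge product with $\overline\Theta$. By \eqref{eq irr}, we get $t_c(\infty)\xi=O(e)$. Hence $\lambda=O(e)$, and so $u(\infty)=O(e)$.

Now apply Lem. \ref{lem eigen} at the point $\infty$. It gives $u=j(t)\eta+O(e)$ for some $\eta\in\Lie G$, and necessarily $\eta=O(|\delta|_J)$. Since $|\cdot|_{r_0}$ and $|\cdot|_{r_1}$ are multiplicative, we can divide \eqref{eq Ju} by $j(t)$ at the cost of a constant, and we obtain
\begin{equation}\label{eq orbit}
\delta=j(\eta x)+O(e).
\end{equation}
Substituting in \eqref{eq df} gives $y(\overline\eta f)=O(e)$, so $\overline\eta=O(e)$ by \eqref{eq irr}. We may therefore assume that $\eta\in\Lie\Delta$ in \eqref{eq orbit}.

\textbf{Step 4:} \emph{conclusion.}
Let $(S_0,\epsilon_0)$ be a pair for which Steps 1--3 are valid, and let $\Delta_1\subset\Delta$ be an open subgroup which moves the elements of $S_0$ by at most $\epsilon_0$. Those steps then apply to $(y\circ g,y')$ for all $g\in\Delta_1$. Since $\Delta_1$ is compact, we may replace $y$ by a translate for which $|\delta|_J$ is minimal. We may also require from the start that $|\delta|_J$ be so small that $g:=\exp(\eta)$ lies in $\Delta_1$. As $x$ is locally analytic, $g(x)=x+\eta x+O(e)$. By \eqref{eq orbit}, the displacement of the pair $(y\circ g,y')$ is $O(e)$. By minimality $|\delta|_J=O(|\delta|_J^2)$, which forces $\delta=0$ when $|\delta|_J$ is small enough. By Step 1, $y=y'$.
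\end{proof}

\subsubsection{}\label{subsub points}
Suppose that a morphism $\iota:U\to X$ is injective on $C$-points for every $C$. Then $\iota$ is injective, since two points with the same image underlie two $C$-points with the same image, for a large enough $C$. Suppose furthermore that $\cH(y)$ is the completion of an algebraic extension of $\cH(\iota(y))$. Then the two fields are equal, as otherwise $\cH(y)$ would have two embeddings over $\cH(\iota(y))$ into some $C$.

\begin{cor}\label{cor L}
Suppose that the inertia subgroup of $G$ has dimension at least $2$. For $\alpha$ large, the map $Y^I_L\to X_\alpha$ is injective, and $\cH(y_\alpha)=\cH(y)$ and $\cO_{X_\alpha,y_\alpha}=\cO^\la_y$ for all $y\in Y_L^I$.
\end{cor}
\begin{proof}
Apply Prop. \ref{prop sep} to the tower $L/K$ and the chart $x$ on $Y^I_L$. Choose $\alpha$ such that each element of $S$ is within $\epsilon$ of $R_\alpha$. Then two $C$-points with the same image in $X_\alpha$ are $(S,\epsilon)$-close and agree on $x$, so they are equal. By \S\ref{subsub points}, the map is injective and $\cH(y_\alpha)=\cH(y)$. So the finite \'etale transition maps in Prop. \ref{prop series}(2) are isomorphisms from $\alpha$ on.
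\end{proof}

\begin{proof}[Proof of Thm. \ref{thm global}]
Here $K_\infty=L$. Let $\alpha$ be as in Cor. \ref{cor L}, let $\mathcal{A}:=\cM(R_\alpha)$, and let $Z\subset X_\alpha$ be the image of $Y^I$. Then $Y^I\to Z$ is a homeomorphism which identifies $\cO^\la$ with $\cO_{X_\alpha}|_Z$. Since $Z$ is compact and $X_\alpha$ is Hausdorff, the global sections of the latter sheaf are $\varinjlim_{W\supset Z}\cO(W)$.
\end{proof}

\section{Descent to an arbitrary tower}\label{sec descent}

In this section, we take $\Delta$-invariants and prove the remaining theorems. Fix $y\in Y$ and a point $w\in Y_L$ above it, and choose $I$ such that $y$ lies over the interior of $I$. Then the germs $(X_\alpha,w_\alpha)$ are smooth.

\subsection{The vector field of $\Delta$}

Let $D\subset\Delta$ be the stabilizer of $w$, and let $\mathcal R\subset\cO^\la_w$ be the subring killed by $\Lie\Delta$.

\begin{lem}\label{lem stalk inv}
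The group $D$ acts on $\mathcal R$ with open stabilizers, it acts faithfully on $\cH(w)$, and $\cO^\la_y=\mathcal R^D$.
\end{lem}
\begin{proof}
An element of $\mathcal R$ is defined on a rational neighbourhood of $w$, and there it is fixed by an open subgroup of $\Delta$. The action on $\cH(w)$ is faithful because $\Delta$ acts freely on $C$-points. By \S\ref{subsec rings}(c), and since $Y_L\to Y$ is a proper map, $\cO^\la_y$ is the ring of $\Delta$-invariant sections of $\cO^\la$ over the fibre $\Delta w$. Such a section is determined by its germ at $w$, which lies in $\mathcal R^D$. Conversely, the translates of a germ in $\mathcal R^D$ form a section over $\Delta w$, which is continuous by the first sentence of this proof.
\end{proof}

\begin{lem}\label{lem unbounded}
Suppose $\Lie\Delta=\Qp\nabla\ne0$. For $\alpha$ large, $\nabla$ acts as an unbounded vector field on $(X_\alpha,w_\alpha)$.
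\end{lem}
\begin{proof}
By \eqref{eq chain}, $\nabla$ acts as $\sum_i\nabla(x_i)\,\partial/\partial x_i$, and the coefficients lie in $\cO_{X_\alpha,w_\alpha}$ for $\alpha$ large. This vector field does not vanish at $w_\alpha$. Indeed, the kernel of $\Jac(x)$ at $w$ is either zero or spanned by $\Theta$, and $\overline\Theta\ne0$.

Suppose that the inertia subgroup of $G$ has dimension at least $2$. By Cor. \ref{cor L}, we may assume $\cH(w_\alpha)=\cH(w)$. Any continuous derivation $\partial$ of this field is bounded, and it satisfies
$$\partial[a]/[a]=p^k\cdot\partial[a^{1/p^k}]/[a^{1/p^k}]$$
for all $k$ and all nonzero $a\in\widehat L^\flat$. So it kills the Teichm\"uller elements, which generate a dense subfield. Hence $\partial=0$, and $\nabla$ is unbounded.

Suppose now that the inertia subgroup of $G$ has dimension $1$. It has infinite image in $\Gamma$, so it meets $\Delta$ in a finite group. Thus there is an unramified character $\psi:G\to\Zp$ with $d\psi(\nabla)\ne0$. By the additive form of Hilbert 90, there is $h\in W(k_L)\subset\Bt^I_L$ with $g(h)=h+\psi(g)$, where $k_L$ is the residue field of $L$. Then $h$ is locally analytic, so it lies in $\cO_{X_\alpha,w_\alpha}$ for $\alpha$ large, and $\nabla h$ is a nonzero constant. On the other hand, by the Ax--Sen--Tate theorem, the closed subfield of $\cH(w_\alpha)$ generated by $h$ is the completion of an algebraic extension of $\Qp$. Every continuous derivation kills it. So $\nabla$ is again unbounded.
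\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Thm. \ref{thm stalk}]
\textbf{Step 1:} \emph{first integrals.}
Let $\cO'$ be a finite \'etale local extension of $\cO^\la_w$, let $\cH'$ be the corresponding extension of $\cH(w)$, and let $\mathcal R'\subset\cO'$ be the subring killed by $\Lie\Delta$. By Prop. \ref{prop series}(2), $\cO'$ is a union of local rings of smooth germs of dimension $n$, with finite \'etale transition maps. We have:
\begin{itemize}
\item[($*$)] if $f\in(\mathcal R')^d$ has independent differentials, and $z\in\A^d$ is its value, then the algebraic closure $E'$ of $\cH(z)$ in $\cH'$ is dense, and $\mathcal R'=\cO_{\A^d,z}(E')$.
\end{itemize}
Indeed, if $\Lie\Delta=0$, then $n=d$ and $f$ is \'etale on each germ. If $\Lie\Delta\ne0$, apply Lem. \ref{lem unbounded} and Lem. \ref{lem integrals}(2) to each germ and take the union. Moreover, such an $f$ exists for some $\cO'$. This is clear if $\Lie\Delta=0$, and it is Lem. \ref{lem integrals}(1) otherwise. We may take $\cO'$ to be Galois over $\cO^\la_w$, with group $H$.

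\textbf{Step 2:} \emph{existence of a chart.}
By ($*$), the residue field of $\mathcal R'$ is dense in $\cH'$, so $H$ acts faithfully on it. By Lem. \ref{lem invariants}, a tangent vector which kills $(\mathcal R')^H=\mathcal R$ also kills $\mathcal R'$. Hence $\mathcal R$ contains $d$ elements with independent differentials. Now ($*$) applies to $\cO'=\cO^\la_w$, and it shows that the residue field of $\mathcal R$ is dense in $\cH(w)$. By Lem. \ref{lem stalk inv} and Lem. \ref{lem invariants} again, there is $f\in(\cO_y^\la)^d$ with independent differentials at $w$.

We claim that a tuple $f\in(\cO^\la_y)^d$ has independent differentials at $w$ if and only if it is a chart near $y$. If $\Lie\Delta=0$, this follows from \eqref{eq chain} by taking determinants. Otherwise, choose a coordinate $v$ of $x$ such that $\nabla v$ is a unit at $w$. Since $\nabla f=0$, the differentials of $f$ are independent exactly when those of $(f,v)$ are. Up to a nonzero constant, \eqref{eq chain} gives
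$$\nabla v\cdot\det\Jac(f)=\det\frac{\partial(f,v)}{\partial x}\cdot\det\Jac(x).$$
As $\det\Jac(x)$ is $t$ times a unit, the claim follows. This proves Item (1).

\textbf{Step 3:} \emph{the stalk.}
Let $f$ be any chart near $y$, and let $z:=f(y)$. By Step 2 and ($*$), we have $\mathcal R=\cO_{\A^d,z}(E')$ with $E'$ dense in $\cH(w)$. The group $D$ fixes $\cO_{\A^d,z}$, so it acts on $\mathcal R$ through its action on $E'$. With $E:=(E')^D$, Lem. \ref{lem stalk inv} gives
$$\cO^\la_y=\cO_{\A^d,z}(E).$$
In particular $E\subset\cH(y)$. By the Ax--Sen--Tate theorem, $\cH(y)\subset\cH(w)^D=\widehat E$. So $E$ is dense in $\cH(y)$, and it equals $E'\cap\cH(y)$, which is the algebraic closure of $\cH(z)$ in $\cH(y)$. This proves Item (2).
\end{proof}

\begin{proof}[Proof of Thm. \ref{thm embed}]
Suppose (1) holds. Let $f$ be a chart on a rational neighbourhood $U_0$ of $y$, and let $(S,\epsilon)$ be as in Prop. \ref{prop sep}. By Thm. \ref{thm stalk}, for each $s\in S$ there is $g_s\in\cO^\la_y$ with $|s-g_s|(y)<\epsilon$, and all the $g_s$ come from one finite \'etale germ over $(\A^d,f(y))$. So there are a space $X$ \'etale over $\A^d$, a rational neighbourhood $U\subset U_0$ of $y$, and a lift $\iota:U\to X$ of $f$, such that the $g_s$ are pulled back from $X$ and $|s-g_s|\le\epsilon$ on $U$.

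Two points of $U(C)$ with the same image in $X$ are $(S,\epsilon)$-close and agree on $f$, so they are equal. By \S\ref{subsub points} and Thm. \ref{thm stalk}, the map $\iota$ is injective, and $\cH(\iota(y_1))=\cH(y_1)$ for all $y_1$ in the interior of $U$. Thm. \ref{thm stalk}(2) at $y_1$ now says that $\cO^\la_{y_1}=\cO_{X,\iota(y_1)}$.

Conversely, suppose (2) holds at $\infty_0$. By Thm. \ref{thm stalk}, we have $\cH(\iota(\infty_0))=\cH(\infty_0)=\widehat K_\infty$. So this field is topologically generated by finitely many locally analytic vectors. If the inertia subgroup of $\Gamma$ had dimension $1$, then its Lie algebra would kill these vectors, by Thm. \ref{thm Sen}. An open subgroup of the inertia subgroup would then act trivially on $\widehat K_\infty$, which is absurd.
\end{proof}

Finally, we describe the action of the Lie algebra. By Thm. \ref{thm stalk}, a chart $f$ near $y$ defines derivations $\partial/\partial f_i$ of $\cO^\la_y$.

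\begin{cor}\label{cor log}
Let $f$ be a chart near $y$, and let $\tau:=\det\Jac(f)$. Then $\tau$ and $d\tau$ do not both vanish at $y$. Moreover, any basis of $\Lie\Gamma$ is an $\cO_y^\la$-basis of the module of vector fields $\sum_i a_i\,\partial/\partial f_i$, with $a_i\in\cO^\la_y$, which preserve the ideal $(\tau)$.
\end{cor}
\begin{proof}
In $\cO^\la_w$ we have $\tau=tv$ with $v$ a unit. The first claim follows, because $t=p^{m_0}\log(1+T)$ has nowhere vanishing differential. For $\xi\in\Lie G$, the element $\xi(\tau)/\tau=d\chi(\xi)+\xi(v)/v$ lies in $\cO^\la_w$. It is killed by $\Lie\Delta$ and fixed by $D$, so it lies in $\cO^\la_y$. Thus $\Lie\Gamma$ preserves $(\tau)$. The module of vector fields preserving $(\tau)$ is free, and it has a basis whose determinant with respect to the $\partial/\partial f_i$ is $\tau$ times a unit. A basis of $\Lie\Gamma$ has the same determinant up to a unit, so it is also a basis of this module.
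\end{proof}

\begin{thebibliography}{GPP26}

\bibitem[Ax70]{Ax70} J. Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra 15 (1970).

\bibitem[BC08]{BC08} L. Berger and P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).

\bibitem[BC16]{BC16} L. Berger and P. Colmez, \emph{Th\'eorie de Sen et vecteurs localement analytiques}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 49 (2016).

\bibitem[Ber02]{Ber02} L. Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).

\bibitem[Ber16]{Ber16} L. Berger, \emph{Multivariable $(\varphi,\Gamma)$-modules and locally analytic vectors}, Duke Math. J. 165 (2016).

\bibitem[Brk93]{Brk93} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[CC98]{CC98} F. Cherbonnier and P. Colmez, \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. 133 (1998).

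\bibitem[Col08]{Col08} P. Colmez, \emph{Espaces vectoriels de dimension finie et repr\'esentations de de Rham}, Ast\'erisque 319 (2008).

\bibitem[FF18]{FF18} L. Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).

\bibitem[GP21]{GP21} H. Gao and L. Poyeton, \emph{Locally analytic vectors and overconvergent $(\varphi,\tau)$-modules}, J. Inst. Math. Jussieu 20 (2021).

\bibitem[GPP26]{GPP26} H. Gao, G. Porat and L. Poyeton, \emph{de Rham theory and locally analytic vectors}, arXiv:2608.00845.

\bibitem[IW20]{IW20} A. Ivanov and J. Weinstein, \emph{The smooth locus in infinite-level Rapoport--Zink spaces}, Compos. Math. 156 (2020).

\bibitem[Ked16]{Ked16} K. Kedlaya, \emph{Noetherian properties of Fargues--Fontaine curves}, Int. Math. Res. Not. (2016).

\bibitem[KL15]{KL15} K. Kedlaya and R. Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque 371 (2015).

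\bibitem[Por24]{Por24} G. Porat, \emph{Locally analytic vector bundles on the Fargues--Fontaine curve}, Algebra Number Theory 18 (2024).

\bibitem[Poy1]{Poy1} L. Poyeton, \emph{Locally analytic vectors and rings of periods}, preprint.

\bibitem[Poy2]{Poy2} L. Poyeton, \emph{Locally analytic vectors and $\Zp$-extensions}, preprint.

\bibitem[Sen80]{Sen80} S. Sen, \emph{Continuous cohomology and $p$-adic Galois representations}, Invent. Math. 62 (1980).

\end{thebibliography}

\end{document}
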